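\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\p}{\mathsf p}
\newcommand{\HNN}{\operatorname{HNN}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Amalgamated Free Products and HNN Extensions]{Absorption and Classification for Amalgamated Free Products and HNN Extensions of Subfactors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a non-degenerate amalgamated free product or HNN extension of type II$_1$ factors over a subfactor $D$ of finite index. We prove that either $D'\cap M=\mathbf C1$, or $M$ is isomorphic over $D$ to $M*_D(D\bar\otimes L(\mathbb F_\infty))$. In the second case $M$ has full fundamental group, and for hyperfinite $D$ the Morita class of the associated category of $D$-bimodules is a complete isomorphism invariant of $M$. In particular, the doubles $N*_DN$ of finite depth hyperfinite subfactors of index greater than $2$ are classified by Morita classes of unitary fusion categories. These results come from an absorption theorem for tracial amalgamated free products of arbitrary index, whose proof needs no group structure.
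\end{abstract}

\maketitle

\section*{Introduction}

In \cite{U06} Y.~Ueda showed that every reduced HNN extension is a corner of an amalgamated free product, and used this to determine factoriality and type. The next question is when two such factors are isomorphic. For hyperfinite algebras amalgamated over a finite dimensional subalgebra it is answered by the work of K.~Dykema and D.~Redelmeier \cite{DR}, together with the recent theorem of OpenAI \cite{OAI} that $L(\mathbb F_2)\cong L(\mathbb F_\infty)$. Here we consider diffuse amalgams, which have been a basic tool of subfactor theory since S.~Popa's work \cite{P93}.

Let $M=M_1*_DM_2$, where $D\subsetneq M_i$ are type II$_1$ factors whose indices are finite and not both $2$, or let $M$ be an HNN extension of a type II$_1$ factor along two proper subfactors $D$, $\theta(D)$ of finite index. Our main result, Theorem \ref{main}, says that {\it one non-scalar element in $D'\cap M$ forces $M\cong M*_D(D\bar\otimes L(\mathbb F_\infty))$, and that for hyperfinite $D$ the factor $M$ is then completely classified by the Morita class of the tensor category of $D$-bimodules generated by the given inclusions}. Thus $M$ forgets the indices, the free components, and even which of the two constructions produced it. When the category is a fusion category, the hypothesis on $D'\cap M$ is automatic and the invariant is purely algebraic (Corollary \ref{fusion}). We do not classify the factors with $D'\cap M=\mathbf C1$, and we work with traces throughout.

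The analytic core is Theorem \ref{absorb}, which has no restriction on the index. Its closest predecessors are the free absorption theorems of OpenAI \cite{OAI}, D.~Shlyakhtenko \cite{S26}, and \L.~Grabowski and M.~Wirth \cite{GW}. From \cite{OAI,S26} we take the idea of obtaining an isomorphism as a limit of automorphisms that almost fix $M$. Our flows are amalgamated versions of those in \cite{S09,S26}, which go back to D.~Voiculescu \cite{V02}, and they are built on his liberation derivation \cite{V99}. The earlier arguments need a small derivation with a nearly {\it prescribed} value on a long element, and they find it by means of free Haar unitaries or semicircular generators. An irreducible subfactor provides neither. The new point is that a small derivation with a merely {\it bounded} value suffices, by a variational argument, and that a random choice produces one. The theorem of \cite{OAI} is not used; it is a special case with scalar amalgam. The rigidity half of the classification rests on a theorem of S.~Vaes \cite{Va}.

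The paper is arranged as follows. In \S1 we fix notation and draw a consequence from Ueda's theorem. In \S2 we prove the absorption theorem and verify its hypotheses for inclusions of finite index. The classification results are in \S3. An appendix treats crossed products by non-outer actions of free groups.

\section{Preliminaries}

Apart from commutants of modules, all von Neumann algebras have separable preduals and fixed faithful normal tracial states $\tau$. Embeddings and automorphisms are unital and trace-preserving. An isomorphism {\it over $Q$} is one that is the identity on $Q$. An inclusion has {\it finite index} if it has a finite Pimsner--Popa basis \cite{PP}.

\subsection{Amalgamated Free Product Setup}
Let $M=M_1*_BM_2$ and let $E$ be the expectation onto $B$. Put $M_i^\circ=M_i\cap\operatorname{Ker}E$ and $\cH_i=L^2M_i\ominus L^2B$. For an alternating sequence $\mathbf i=(i_1,\dots,i_n)$, a {\it word of type $\mathbf i$} and length $n$ is an element of the linear span of $M_{i_1}^\circ\cdots M_{i_n}^\circ$. The closure of this span is $\cH_{\mathbf i}=\cH_{i_1}\otimes_B\cdots\otimes_B\cH_{i_n}$.

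The algebra $M_{\rm alg}$ spanned by $B$ and the words is the algebraic amalgamated free product. Indeed, if $a$ is a finite row over $M_i^\circ$ and $s$ is the support of $E(a^*a)$, then $a=as$, and $\sum a_k\otimes\xi_k$ is null only if $s\xi=0$. So null tensors vanish algebraically. Homomorphisms and derivations of $M_{\rm alg}$ may therefore be defined on the two components separately.

We write $P=B'\cap M$. For $y\in P$ and $a\in M$ one has $E(ya)=E(ay)$. A {\it loop} is a word of type $(1,\dots,2)$ that belongs to $P$.

\begin{lemma}\label{algebraic}
Every $B$-central vector of $\cH_{\mathbf i}$ is a limit of words of type $\mathbf i$ in $P$.
\end{lemma}
\begin{proof}
Let $\rho:B\to s\MM_k(B)s$ be a normal unital homomorphism. We show by induction that a column $\xi$ over $\cH_{\mathbf i}$ with $\rho(b)\xi=\xi b$ is a limit of columns of words with the same property. If a matrix $\eta$ over $\cH_i$ satisfies $\rho(b)\eta=\eta\rho'(b)$, then so does the bounded matrix $\eta_r-E(\eta_r)$, where $\eta_r=\eta1_{[0,r]}(|\eta|)$, and it tends to $\eta$. This settles length one.

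In general $\xi$ is a central vector of $\mathcal G\otimes_B\cH_{(i_2,\dots,i_n)}$, with $\mathcal G=s\cH_{i_1}^k$. Its vector functional on the semifinite algebra $\End(\mathcal G_B)$ has a density commuting with $\rho(B)$. Cutting by spectral projections of this density and by central projections of $B$, we may replace $\mathcal G$ by a subbimodule that is finitely generated on the right. A basis of it is a matrix $\eta$ as above, and $\xi=\eta\otimes\xi'$ with $\rho'(b)\xi'=\xi'b$. Now approximate first $\xi'$ and then $\eta$.
\end{proof}

\subsection{HNN Extension Setup}
For embeddings $\pi_0,\pi_1:D\to N$, let $\HNN(N;D)$ be the reduced HNN extension \cite{U05} whose stable unitary conjugates $\pi_1$ to $\pi_0$. If $\pi_0$ and $\pi_1$ are already unitarily conjugate in $N$, then changing the stable unitary gives
\begin{equation}\label{inner}
\HNN(N;D)\cong N*_D(D\bar\otimes L(\mathbb Z))\quad\text{over }N.
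\end{equation}
Ueda's theorem \cite[Proposition 2.1]{U06} states that
\begin{equation}\label{ueda}
\MM_2(\HNN(N;D))\cong\MM_2(N)*_{D\oplus D}\MM_2(D)\quad\text{over }\MM_2(N),
\end{equation}
where $D\oplus D$ sits in $\MM_2(N)$ through $\pi_0\oplus\pi_1$. We also use the following companion (compare \cite[\S\S2.5]{U06}):
\begin{equation}\label{diag}
\MM_n(Q_1*_B\cdots*_BQ_n)=(Q_1\oplus\cdots\oplus Q_n)*_{B^n}\MM_n(B).
\end{equation}
It holds because the entries of an alternating product of centered diagonal matrices and off-diagonal matrices over $B$ are sums of reduced words. The next lemma is an instance of the independence of a graph of algebras from its maximal subtree, cf.~\cite{FF}.

\begin{lemma}\label{edges}
Suppose that each of $B$, $C$ is embedded in each of $M$, $N$. Then, over $M$,
\[
\HNN(M*_CN;B)\cong\HNN(M*_BN;C).
\]
\end{lemma}
\begin{proof}
By \eqref{ueda} and \eqref{diag}, the $2\times2$ matrix algebra over either side is the free product over $M\oplus N$ of $(M\oplus N)*_{B\oplus B}\MM_2(B)$ and $(M\oplus N)*_{C\oplus C}\MM_2(C)$. Compress by $1\oplus0$.
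\end{proof}

\subsection{Bimodules and Stabilization}
We write $\cK\preceq\cK'$ if the bimodule $\cK$ embeds in a countable multiple of $\cK'$, and $\cK\sim\cK'$ if this holds in both directions. A bimodule is {\it finite} if it is finitely generated on each side, and {\it discrete} if it is a direct sum of finite ones.

For any inclusion $B\subseteq M$ put
\[
M^\sharp=M_B^\sharp=M*_B(B\bar\otimes L(\mathbb F_\infty)),\qquad \cL_B=L^2M\otimes_BL^2M .
\]
The inclusion is {\it absorbing} if $M\cong M^\sharp$ over $B$. We generate $L(\mathbb F_\infty)$ by free standard circular elements $c_1,c_2,\dots$. The $M$-bimodules $\overline{Mc_jM}$ and $\overline{Mc_j^*M}$ are mutually orthogonal copies of $\cL_B$, and $M^\sharp$ is the $M$-valued circular algebra of $\cL_B^{\oplus\infty}$ \cite{S99}. This construction is functorial for unitary bimodule maps and turns direct sums into free products over $M$. Hence the following isomorphisms hold over $M$, where $C\subseteq M$ is another subalgebra:
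\begin{itemize}
\item[(S1)] $(M^\sharp)^\sharp\cong M^\sharp$, and $M_C^\sharp\cong M_B^\sharp$ if $\cL_C\sim\cL_B$;
\item[(S2)] $\big(M*_C(C\bar\otimes L(\mathbb Z))\big)_B^\sharp\cong M_B^\sharp$ if $\cL_C\preceq\cL_B$.
\end{itemize}
By \cite[Theorem 1.1]{IPP} we also have
\begin{equation}\label{commutant}
L(\mathbb F_\infty)'\cap M^\sharp=B.
\end{equation}

\section{Absorption}

In this section $M=M_1*_BM_2$ and $\cL=\cL_B$.

\begin{assumption}\label{ass}
{\rm(a)} $P'\cap M=B$. {\rm(b)} The unit is a sum of projections $e\in\cZ(B)$, each of which admits two loops $y_1,y_2$ of the same length with $E(y_i^*y_j)=\delta_{ij}e$.
\end{assumption}

By \eqref{commutant}, condition (a) is necessary for absorption. If $B$ is a factor, then by Lemma \ref{algebraic} condition (b) says that some tensor power of $\cH_1\otimes_B\cH_2$ has two linearly independent central vectors.

\subsection{Estimates for Products of Loops}
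Fix $e,y_1,y_2$ as in (b). The letter $\kappa$ denotes constants that depend only on these data. For $I=(i_1,\dots,i_n)\in\{1,2\}^n$ put $y_I=y_{i_1}\cdots y_{i_n}$, and set
\[
h_n=2^{-n}\sum_{|I|=n}y_Iy_I^*,\qquad h_n'=2^{-n}\sum_{|I|=n}y_I^*y_I .
\]
The map $\xi\mapsto2^{-n}\sum_{|I|=n}y_I\xi y_I^*$ is denoted by $\Phi_n$ on $L^2M$ and by $\Psi_n$ on $\cL$. Both are $B$-bimodular.

Let $\p$ be the projection of $L^2M$ onto the closed span of the words that begin in $M_1^\circ$. A word $y$ of type $(1,\dots,2)$ is upper triangular with respect to $\p$:
\[
y=S(y)+R(y)+T(y)^*,\qquad S(y)=y\p,\quad R(y)=\p y(1-\p),\quad T(y)=y^*(1-\p).
\]
Here $S(y)$ and $T(y)$ act by concatenation. Write $S_I=S(y_I)$ and $T_I=T(y_I)$, with $S_\emptyset=\p$ and $T_\emptyset=1-\p$. For fixed $|I|$ the $S_I$ are partial isometries with orthogonal ranges, and so are the $T_I$. Multiplying triangular matrices gives
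\begin{equation}\label{tri}
y_I=S_I+T_I^*+\sum_{I=(I',i,I'')}S_{I'}R(y_i)T_{I''}^*\qquad(I\ne\emptyset).
\end{equation}

\begin{lemma}\label{bounds}
We have $\|h_n\|,\|h'_n\|,\|\Phi_n\|\le\kappa$ and $\|\Psi_n\|\le\kappa(n+1)^22^{-n/2}$.
\end{lemma}
\begin{proof}
The terms of \eqref{tri} with $|I'|=k$ form a column, indexed by $I$, of norm at most $\kappa2^{k/2}$, and a row of norm at most $\kappa2^{(n-k)/2}$. Summing over $k$ bounds $h_n'$ and $h_n$. The Cauchy--Schwarz inequality then bounds $\Phi_n$.

The operators in \eqref{tri} are right $B$-linear, so they act on $\cL$ and commute with the right action of $M$. Right multiplication by $y_I^*$ has norm at most $\kappa(n+1)$, by \eqref{tri}. Orthogonality of the ranges gives
\[
\Big\|\sum S_{I'}Z_{I',I''}T_{I''}^*\Big\|\le\Big(\sum\|Z_{I',I''}\|^2\Big)^{1/2}
\]
for fixed $|I'|$, $|I''|$ and arbitrary operators $Z_{I',I''}$. So each of the $n+2$ groups of terms in \eqref{tri} contributes at most $\kappa(n+1)2^{-n/2}$ to $\|\Psi_n\|$.
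\end{proof}

Let $c$ be one of the $c_j$. For $H\in B'\cap M^\sharp$ let $\partial_H$ be the derivation of $M_{\rm alg}$ that is $0$ on $M_1$ and $a\mapsto aH-Ha$ on $M_2$. For each $a\in M_{\rm alg}$ there are finitely many $a_\nu,b_\nu\in M$, independent of $H$, with
\begin{equation}\label{finite}
\partial_H(a)=\sum_\nu a_\nu Hb_\nu .
\end{equation}
For $n\ge2$ and scalars $g_J$ of modulus one, $|J|=n$, define
\[
x=2^{-n/2}\sum_Jg_Jy_J,\qquad
H_J=\sum_{\substack{J=(J',J'')\\J',J''\ne\emptyset}}y_{J'}^*\,c\,y_{J''}^*,\qquad
G=\frac{2^{-n/2}}{n-1}\sum_J\overline{g_J}\,H_J .
\]
All the summands $y_{J'}^*cy_{J''}^*$ are orthogonal. Hence $E(xx^*)=e$, $\|H_J\|_2^2\le n$ and $\|G\|_2^2\le1/(n-1)$.

\begin{lemma}\label{random}
For every $n$ the $g_J$ can be chosen so that $\|\partial_{G-G^*}(x)\|_2\le\kappa$.
\end{lemma}
\begin{proof}
We first show that every derivation $\partial:M_{\rm alg}\to\cL$ satisfies
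\begin{equation}\label{offdiag}
2^{-n}\sum_{|J|=n}\|\partial y_J\|^2\le\kappa n\mu^2,\qquad\mu=\max_j\|\partial y_j\|.
\end{equation}
Let $V_k(J)$ be the $k$-th term in the Leibniz expansion of $\partial y_J$. The mean of $\|V_k(J)\|^2$ is at most $\kappa\mu^2$, by Lemma \ref{bounds}. For $k<m$ write $J=(J',i,I,j,J'')$, with $i$ and $j$ in the positions $k$ and $m$. The mean of $\langle V_k(J),V_m(J)\rangle$ over $J',I,J''$ is
\[
\big\langle\Psi_{m-k-1}^*\big(y_i^*h'_{k-1}\,\partial y_i\big),\ (\partial y_j)\,h_{n-m}y_j^*\big\rangle .
\]
Since $\sum_r\|\Psi_r\|<\infty$, this proves \eqref{offdiag}.

Next we show that
\begin{equation}\label{ondiag}
\Big\|2^{-n}\sum_{|J|=n}\partial_{H_J}(y_J)\Big\|_2\le\kappa n.
\end{equation}
Identify $\overline{McM}$ with $\cL$. By \eqref{finite}, it is enough to fix $a,b\in M$ and $j\in\{1,2\}$ and to estimate the sum over $k,m$ of the means of
\[
y_{j_1}\cdots y_{j_{k-1}}\,a\,(y_{j_1}\cdots y_{j_m})^*\otimes(y_{j_{m+1}}\cdots y_{j_n})^*\,b\,y_{j_{k+1}}\cdots y_{j_n}
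\]
over those $J$ with $j_k=j$. This mean equals
\begin{align*}
&(\Phi_{k-1}\otimes\Phi_{n-m}^*)\big(a\,\Psi_{m-k}^*(y_j^*\otimes b)\big)&&\text{if }m\ge k,\\
&(\Phi_m\otimes\Phi_{n-k}^*)\big(\Psi_{k-1-m}(a\otimes y_j^*)\,b\big)&&\text{if }m<k.
\end{align*}
So \eqref{ondiag} follows from Lemma \ref{bounds}.

Now let the $g_J$ be independent and uniformly distributed on the circle. For any vectors $v_{JK}$,
\[
\mathbb E\Big\|\sum\overline{g_J}g_Kv_{JK}\Big\|^2\le\Big\|\sum v_{JJ}\Big\|^2+\sum\|v_{JK}\|^2,\qquad
\mathbb E\Big\|\sum g_Jg_Kv_{JK}\Big\|^2\le2\sum\|v_{JK}\|^2.
\]
Apply the first inequality to $v_{JK}=\partial_{H_J}(y_K)$ and the second to $v_{JK}=\partial_{H_J^*}(y_K)$. By \eqref{offdiag} and \eqref{ondiag}, both right-hand sides are at most $\kappa n^24^n$. Thus $\mathbb E\|\partial_G(x)\|_2^2$ and $\mathbb E\|\partial_{G^*}(x)\|_2^2$ are at most $\kappa$.
\end{proof}

\subsection{Trace-Preserving Flows}
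Let $\mathcal A\subset M^\sharp$ be the $*$-algebra generated by $M_1$, $M_2$ and all the $c_j$. Extend $\partial_{G-G^*}$ to a $*$-derivation $\delta$ of $\mathcal A$ by $\delta(c)=-x$ and $\delta(c_j)=0$ for $c_j\ne c$.

\begin{proposition}\label{flow}
We have $\tau\circ\delta=0$. There is a one-parameter group $\theta_t$ of automorphisms of $M^\sharp$ over $M_1$ with $\frac d{dt}\theta_t(w)=\theta_t(\delta w)$ for all $w\in\mathcal A$.
\end{proposition}
\begin{proof}
Let $u=y_{J'}^*$ and $v=y_{J''}^*$, with $J',J''\neq\emptyset$. Let $\delta_0$ be the derivation that extends $\partial_{ucv}$, sends $c^*$ to $-vu$, and kills $c$ and all the other $c_j,c_j^*$. Then $\delta$ is a linear combination of such derivations and of their conjugates $w\mapsto\delta_0(w^*)^*$. So it suffices to show that $\tau\circ\delta_0=0$.

Regard $M^\sharp$ as $M_1^\sharp*_BM_2$. Let $w\mapsto\sum w'\otimes_Bw''$ be the derivation that is $0$ on $M_1^\sharp$ and $a\mapsto a\otimes1-1\otimes a$ on $M_2$. We claim that
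\begin{equation}\label{conj}
\sum\tau\big(E(w'u)E(vw'')\big)=\tau(wvu).
\end{equation}
For a reduced product $w$, both sides vanish unless $w$ has the type of $y_{J'}y_{J''}$. In that case only one term on the left survives: the one in which $w$ is cut at the length of $y_{J'}$. This cut follows a letter from $M_2^\circ$, so it has the sign $+$. It gives $\tau(wvu)$ because $u$ and $v$ commute with $B$.

Now let $w$ be a monomial. Then
\[
\tau(\delta_0w)=\sum\tau(c\,vw''w'u)-\sum_{w=w_1c^*w_2}\tau(w_1vuw_2).
\]
Expand the first sum by the pairing rule $\tau(cz)=\sum_{z=z_1c^*z_2}\tau(E(z_1)E(z_2))$. The terms belonging to a fixed factorization $w=w_1c^*w_2$ add up to the left-hand side of \eqref{conj} for $w_2w_1$. Hence the two sums cancel.

To integrate $\delta$, take a unitary $U$ and an element $z$ of $B'\cap M^\sharp$. Let $\pi_{U,z}:\mathcal A\to M^\sharp$ be the $*$-homomorphism that is $\operatorname{Ad}U$ on $M_2$, sends $c$ to $z$, and fixes $M_1$ and the other $c_j$. The equations
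\[
\dot U=-\pi_{U,z}(G-G^*)U,\qquad\dot z=-\pi_{U,z}(x)
\]
define a real analytic vector field on the Banach manifold of such pairs. Let $(U_t,z_t)$ be the local solution through $(1,c)$, and let $\theta_t=\pi_{U_t,z_t}$. Then $\frac d{dt}\theta_t=\theta_t\circ\delta$. The analytic function $\tau(\theta_t(w))$ has all its derivatives equal to zero at $t=0$. So $\theta_t$ preserves $\tau$ and extends to an endomorphism of $M^\sharp$. The curve $s\mapsto(\theta_t(U_s)U_t,\theta_t(z_s))$ solves the same equations, so $\theta_t\theta_s=\theta_{t+s}$ for small $s,t$. Thus the $\theta_t$ are automorphisms and extend to a one-parameter group.
\end{proof}

\subsection{The Absorption Theorem}
For large $n$ these flows hardly move $M$. To first order they push $c$ toward $M$, and their second order terms stay bounded. We show that this is enough.

\begin{theorem}\label{absorb}
Under Assumption \ref{ass}, $M=M_1*_BM_2$ is isomorphic over $M_1$ to $M*_B(B\bar\otimes L(\mathbb F_\infty))$.
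\end{theorem}
\begin{proof}
Call a sequence $(\alpha_k)$ of automorphisms of $M^\sharp$ over $M_1$ {\it admissible} if $\|\alpha_k(a)-a\|_2\to0$ for all $a\in M$. Fix $r$, and put $\cH=(L^2M^\sharp)^r$ and $\mathbf c=(c_1,\dots,c_r)$. Let $\mathsf q$ be the projection onto $\cH\ominus(L^2M)^r$, and define
\[
\phi(\zeta)=\inf\big\{\liminf_k\|\mathsf q\alpha_k\zeta\|^2:(\alpha_k)\text{ admissible}\big\},\qquad\zeta\in\cH.
\]
The function $\phi^{1/2}$ is $1$-Lipschitz and homogeneous. The main task is to prove that $\phi(\mathbf c)=0$.

{\it Step 1.} Suppose that $(\alpha_k)$ is admissible and that $\alpha_k\zeta=\zeta_1+m_k+\rho_k$, where $m_k\in(L^2M)^r$ and $\rho_k\to0$ weakly. Then
\begin{equation}\label{key}
\phi(\zeta)\le\phi(\zeta_1)+\limsup_k\|\rho_k\|^2.
\end{equation}
Indeed, take an admissible $(\beta_l)$ with $\lim\|\mathsf q\beta_l\zeta_1\|^2\le\phi(\zeta_1)+\varepsilon$, and such that $\beta_l^{-1}\mathsf q\beta_l\zeta_1$ has a weak limit $\chi$. For fixed $k$ we have $\mathsf q\beta_lm_k\to0$, so
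\[
\limsup_l\|\mathsf q\beta_l\alpha_k\zeta\|^2\le\phi(\zeta_1)+\varepsilon+2|\langle\chi,\rho_k\rangle|+\|\rho_k\|^2 .
\]
A diagonal sequence $\beta_{l(k)}\alpha_k$ is admissible and gives \eqref{key}.

{\it Step 2.} Put
\[
f(\zeta)=\limsup_{\sigma\downarrow0}\frac{\phi(\mathbf c+\sigma\zeta)-\phi(\mathbf c)}\sigma,\qquad
\mathfrak C=\{\eta\in\cH:f(\zeta)\le f(\zeta-\eta)\text{ for all }\zeta\in\cH\}.
\]
Since $f$ is Lipschitz and positively homogeneous, $\mathfrak C$ is a closed convex cone. If $\mathbf c\in\mathfrak C$, then $0=f(0)\le f(-\mathbf c)=-2\phi(\mathbf c)$, as desired.

Fix $j\le r$ and $e,y_1,y_2$ as in (b), and take $c=c_j$. We identify $L^2M^\sharp$ with the $j$-th coordinate of $\cH$. Let $x_n,\delta_n,\theta^n_t$ be given by Lemma \ref{random} and Proposition \ref{flow}. By \eqref{finite}, $\|\delta_na\|_2\to0$ for $a\in M_{\rm alg}$, so $(\theta^n_t)_n$ is admissible for each $t$. Also $\sup_n\|\delta_nw\|_2<\infty$ for $w\in\mathcal A$, and $\|\delta_nx_n\|_2\le\kappa$.

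Let $W_t=(\theta_t^n)_n$ act on a Hilbert space ultrapower $\cH^\omega$, and put $X=(x_n)_n$. The subspace on which $W_t$ is strongly continuous contains $\cH$ and $X$. Moreover
\[
\|W_tX-X\|\le\kappa|t|,\qquad\|W_t\mathbf c-\mathbf c+tX\|\le\kappa t^2 .
\]
So the generator of $W_t$ on this subspace maps $\mathbf c$ to $-X$, and $X$ is in its domain. If $\Xi$ is the image of $X$, then
\begin{equation}\label{taylor}
W_t\mathbf c=\mathbf c-tX-\tfrac{t^2}2\,\Xi+o(t^2).
\end{equation}

Let $\eta$ be the projection of $\Xi$ to $\cH$. We claim that $\eta\in\mathfrak C$. Given $\zeta\in\cH$, put $\sigma=t^2/2$. By \eqref{taylor}, the vector $W_t(\mathbf c+\sigma\zeta)+tX$ has projection $\mathbf c+\sigma(\zeta-\eta)+o(\sigma)$ to $\cH$, and its component orthogonal to $\cH$ has norm $O(\sigma)$. Applying \eqref{key} to a subsequence of $(\theta_t^n)_n$, with $m_n=-tx_n$, we obtain
\[
\phi(\mathbf c+\sigma\zeta)\le\phi(\mathbf c+\sigma(\zeta-\eta))+o(\sigma).
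\]
This proves the claim.

{\it Step 3.} For $w\in\mathcal A$, the second derivative of $t\mapsto\langle\theta_t^nx_n,w\rangle$ is bounded by $\|\delta_nx_n\|_2\|\delta_nw\|_2$, hence uniformly in $n$. Therefore $\eta$ is the weak limit of $\delta_nx_n$ along $\omega$. It follows that $\eta\in\overline{McM}\oplus\overline{Mc^*M}$. Since $\delta_n$ is skew-symmetric,
\begin{equation}\label{mean}
\langle\eta,bc\rangle=\lim_\omega\langle x_n,bx_n\rangle=\langle ec,bc\rangle\qquad(b\in B).
\end{equation}

For unitaries $u,v\in P$, functoriality gives an automorphism $\gamma$ of $M^\sharp$ over $M$ that sends $c$ to $ucv$ and fixes the other circular elements. The sequences $(\gamma^{-1}\theta^n_t\gamma)_n$ are admissible. Since $W_t(ucv)=u(W_tc)v$, they satisfy \eqref{taylor} with $uXv$ and $u\gamma^{-1}(\Xi)v$ in place of $X$ and $\Xi$. So Step 2 also gives $u\gamma^{-1}(\eta)v\in\mathfrak C$. The maps $\xi\mapsto u\gamma^{-1}(\xi)v$ form a group of unitaries, which acts by
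\[
acb\mapsto(uau^*)\,c\,(v^*bv),\qquad ac^*b\mapsto(uav)\,c^*(ubv).
\]
Taking $u$ scalar shows that $\overline{Mc^*M}$ has no non-zero invariant vector. By (a), the invariant vectors of $\overline{McM}$ form $\overline{Bc}$. By \eqref{mean}, the projection of $\eta$ to the invariant vectors is therefore $ec$. This projection lies in the closed convex hull of the orbit of $\eta$, so $ec_j\in\mathfrak C$. Summing over $e$ and $j$ gives $\mathbf c\in\mathfrak C$. Hence $\phi(\mathbf c)=0$.

{\it Step 4.} The rest is the approximation argument of \cite[Proposition 1.1]{S26}. Letting $r\to\infty$, we find an admissible $(\alpha_k)$ such that the $L^2$-distance from $\alpha_k(w)$ to $M$ tends to zero for each $w=c_j$. The elements $w$ with this property form a von Neumann algebra containing $M$, so every $w\in M^\sharp$ has it.

Let $(w_l)$ be $\|\cdot\|_2$-dense in $M^\sharp$. Starting from $\beta_0=\mathrm{id}$, choose inductively $\beta_l=\beta_{l-1}\alpha_{k(l)}^{-1}$ and increasing finite sets $F_l\subset M$ with dense union, so that
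\begin{itemize}
\item $\|\beta_l(a)-\beta_{l-1}(a)\|_2<2^{-l}$ for $a\in F_{l-1}$;
\item each of $w_1,\dots,w_l$ is within $2^{-l}$ of $\beta_l(F_l)$.
\end{itemize}
Then $\beta_l|_M$ converges pointwise to an embedding $M\to M^\sharp$ over $M_1$. Its range is dense, so it is surjective.
\end{proof}

\subsection{The Finite Index Case}
The next proposition allows a finite dimensional center, so that it applies to the right-hand side of \eqref{ueda}.

\begin{proposition}\label{dichotomy}
Let $M_1,M_2$ be type II$_1$ factors containing $B$ properly and with finite index, and let $\cZ(B)$ be finite dimensional. Put $\lambda_i=\sum_e[eM_ie:Be]$, where $e$ runs over the minimal projections of $\cZ(B)$. Suppose that $\lambda_1>2$ and that $eM_1e\ne Be$ for every $e$. If $P\ne\cZ(B)$, then Assumption \ref{ass} holds.
\end{proposition}
\begin{proof}
Choose finite right $B$-bases $\mathfrak m_i$ of $M_i^\circ$. Then $\sum_{m\in\mathfrak m_i}mm^*=d_i:=\lambda_i-1$, where $d_1>1$ and $d_2\ge1$. Put $d=d_1d_2$. Products of basis elements are bases of the $\cH_{\mathbf i}$. These bimodules have finite dimensional endomorphism algebras, and their bounded vectors, in particular their central vectors, are words. The maps $\Theta_i(z)=\sum_{m\in\mathfrak m_i}mzm^*$ preserve $P$. Note also that $e\cH_1e'$, $e\cH_2$ and $\cH_2e$ are non-zero for all minimal $e,e'$.

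{\it Step 1. There are words $u,v\in P$ of types $(1,\dots,1)$ and $(2,\dots,2)$ with $E(u^*u)=E(v^*v)=1$.} It suffices to find one non-zero word in $P$ of either type. For then alternate applications of the $\Theta_i$ give words of both types with full support in $\cZ(B)$, which can be normalized.

Suppose that there is no such word. Since $P\ne\cZ(B)$, there is then a non-zero word $z\in P$ of type $(2,\dots,1)$. The component of $\Theta_1(z)$ of length one more than $z$ is central and of type $(1,\dots,1)$, so it vanishes. Removing its first letter shows that, for every $m\in M_1^\circ$, the element $zm^*$ has no component of the length of $z$. Removing all but the last letter of $z$, we find $0\ne a\in M_1^\circ$ with $aM_1^\circ\subseteq B$. Then $a^*aM_1^\circ\subseteq M_1^\circ$, so $a^*a\in B$. Let $s$ be the trace of the left support of $a$. The right $B$-modules $\overline{aB}$ and $\overline{aM_1^\circ}$ have dimension at most $s$ each, whereas $\overline{aM_1}$ has dimension $\lambda_1s$. This contradicts $\lambda_1>2$.

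{\it Step 2. Condition {\rm(b)} holds.} Put $u_n=(\Theta_1\Theta_2)^n(u)$ and $v_n=(\Theta_2\Theta_1)^n(v)$. Thus $u_n=\sum_wwuw^*$, where $w$ runs over the basis of $(\cH_1\otimes_B\cH_2)^{\otimes n}$. If $A$ is a right $B$-linear map from words of this type to sums of words ending in $M_2^\circ$, then
\begin{equation}\label{cap}
\Big\|\sum_w(Aw)uw^*\Big\|_2^2=\sum_w\|Aw\|_2^2 .
\end{equation}
In particular $E(u_n^*u_n)=d^n$, and likewise $E(v_n^*v_n)=d^n$.

The loops $eu_nv$ and $euv_n$ are non-zero and have the same length. Suppose that they are proportional, with $2n$ greater than the length of $u$. Apply \eqref{cap} to $e$ times the projection away from the words that begin with $u$. It shows that $e\cH_{\mathbf i}=\overline{euB}$, where $\mathbf i$ is the type of $u$. The left side has dimension at least $d_1\tau(e)$ and the right side has dimension $\tau(e)$, a contradiction. Orthonormalizing and summing over $e$, we get loops $y_1,y_2$ with $E(y_i^*y_j)=\delta_{ij}1$. We use the notation of \S\S2.1 for them.

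{\it Step 3. Let $(h,h')$ be a weak limit point of $(h_k,h_k')$. Then}
\begin{equation}\label{limit}
\lim_n\langle a,\Phi_n(b)\rangle=\tau\big(E(ah)E(b^*h')\big)\qquad(a,b\in eMe).
\end{equation}
For $s\ge1$ consider the bimodular contractions $\Lambda_j(\xi)=S_j^*(\xi y_j)$ on $e(\cH_1\otimes_B\cH_2)^{\otimes s}e$, and put $\Lambda=(\Lambda_1+\Lambda_2)/2$. We first show that $\|\Lambda\|<1$. Otherwise $\Lambda$ is isometric on a non-zero subbimodule, on which $\xi y_j=y_j\Lambda(\xi)$ for $j=1,2$. For words $\xi_1,\dots,\xi_l$ in this subbimodule we get
\[
\xi_1\cdots\xi_l\,y_j=y_j\,\Lambda(\xi_1)\cdots\Lambda(\xi_l).
\]
If $\xi_1\cdots\xi_l$ is longer than $y_j$, it therefore lies in the ranges of both $S_1$ and $S_2$, and so is zero. But the tensor powers of a non-zero bimodule over the factor $Be$ are non-zero.

By Lemma \ref{bounds} it is enough to prove \eqref{limit} for $a,b\in eM_{\rm alg}e$. Take $k$ so large that, whenever $|I'|=|I''|=k$, the element $ay_{I'}$ is a sum of words ending in $M_2^\circ$ and $y_{I''}b$ is a sum of words beginning in $M_1^\circ$. For $J=(I',I,I'')$ we have
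\[
\langle ay_J,y_Jb\rangle=\sum\langle\alpha y_Iy_{I''},\,y_{I'}y_I\beta\rangle ,
\]
where $\alpha$ and $\beta$ run over the components of $ay_{I'}$ and $y_{I''}b$ of one and the same type $(1,\dots,2)$. Average over $|I|=l$. According as $\alpha$ is longer or shorter than $y_{I'}$, the mean of a term is
\[
\big\langle\Lambda^l(S_{I'}^*\alpha)\,y_{I''},\beta\big\rangle\qquad\text{or}\qquad\big\langle y_{I''},\Lambda^l(S(\alpha)^*y_{I'})\,\beta\big\rangle ,
\]
and it tends to $0$. The remaining term is $\tau\big(E(y_{I'}^*ay_{I'})E(y_{I''}b^*y_{I''}^*)\big)$. Averaging over $I',I''$, we see that the limit in \eqref{limit} equals $\tau(E(ah_k)E(b^*h_k'))$ for all large $k$. This proves \eqref{limit}.

{\it Step 4. Condition {\rm(a)} holds.} We first show that $\|u_n\|=O(d^{n/2})$. The block $(1-\p)u_n(1-\p)$ vanishes. The two off-diagonal blocks are a concatenation operator and the adjoint of one, so they have norm $d^{n/2}$. As $w$ runs over the basis of $\cH_1\otimes_B\cH_2$, the rows $(S(w))$ and $(R(w))$ have norms at most $1$ and $d^{1/2}$. Hence
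\[
\|\p u_{n+1}\p\|\le\|\p u_n\p\|+2d^{(n+1)/2},
\]
and the estimate follows because $d>1$.

So the elements $z_n=d^{-n}u_nvhv^*u_n^*$ are uniformly bounded. For $b\in M_{\rm alg}$ and large $n$, \eqref{cap} gives $\|bu_nvy_I\|_2^2=d^n\|b\|_2^2$ for all $I$, whence $\tau(b^*bz_n)=\tau(b^*b)$. Therefore $z_n\to1$ weakly.

Let $a\in(P'\cap M)e$. Since $E(h)=1$, we may subtract an element of $Be$ and assume that $E(ah)=0$. As $\langle a,\Phi_n(a)\rangle=\tau(a^*ah_n)$, formula \eqref{limit} gives $ah=0$. Since $a$ commutes with $u_nv$, we get $az_n=0$ for all $n$. Thus $a=0$.
\end{proof}

\section{Classification}

\subsection{Existence and Uniqueness of Embeddings}
Call an inclusion $B\subseteq M$ {\it saturated} if $P=B'\cap M$ is of type II$_1$ and $P'\cap M=B$. By \eqref{commutant}, every inclusion $B\subseteq M^\sharp$ is saturated, and hence so is every absorbing inclusion.

\begin{lemma}\label{fell}
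Let $B\subseteq M$ be saturated and let $\cK$ be a discrete $Q$-$B$-bimodule.
\begin{itemize}
\item[(1)] The center of $\End_{Q\text{-}M}(\cK\otimes_BL^2M)$ is contained in $\End_{Q\text{-}B}(\cK)\otimes1$.
\item[(2)] If $\cK$ is contained in a $Q$-$M$-bimodule, then $\overline{\cK M}\sim\cK\otimes_BL^2M$. Consequently, for a $Q$-$M$-bimodule $\cY$, $\cK\preceq\cY$ implies $\cK\otimes_BL^2M\preceq\cY$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Write $\cK=s(\ell^2\otimes L^2B)$. The endomorphism algebra lies in $s(\mathbb B(\ell^2)\bar\otimes M)s$ and contains $s(1\otimes P)$. So the entries of a central element lie in $P'\cap M=B$.

(2) We may assume that $\cK\cong s(L^2B)^n$, with left action $\rho$. The corresponding row $\xi$ of vectors of $\cK$ satisfies $q\xi=\xi\rho(q)$. Let $\xi=V|\xi|$ be its polar decomposition over $\MM_n(M)$. Then $V$ is a $Q$-$M$-linear partial isometry from $s(L^2M)^n$ onto $\overline{\cK M}$, and $E(|\xi|^2)=s$. A central projection $z$ of the endomorphism algebra with $Vz=0$ has entries in $B$, by (1). Hence $z=E(z|\xi|^2)=0$. So $V^*V$ has full central support.
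\end{proof}

\begin{lemma}\label{embed}
Let $B\subseteq M$ be saturated, with $M$ a factor. Let $\cK$ be a discrete $Q$-$B$-bimodule, faithful on the left, with $\overline\cK\otimes_Q\cK\preceq{}_BL^2M_B$. Then there is an embedding $\pi:Q\to M$ with ${}_\pi L^2M\sim\cK\otimes_BL^2M$. Every embedding $\pi'$ with ${}_{\pi'}L^2M\preceq\cK\otimes_BL^2M$ is unitarily conjugate to $\pi$.
\end{lemma}
\begin{proof}
We may replace $\cK$ by $\cK^{\oplus\infty}$. Let $\mathcal E$ be the endomorphism algebra of $\cY=\cK\otimes_BL^2M$, with the semifinite trace $\operatorname{Tr}$ given by the right $M$-dimension. Its corners coming from finite subbimodules of $\cK$ are finite and contain unital images of $P$. So $\mathcal E$ is of type II$_\infty$.

Let $\cK_1,\cK_2\subseteq\cK$ be finite, and let $z\in\cZ(Q)$ be the left support of $\cK_1$. Then $L^2(Qz)\preceq\cK_1\otimes_B\overline{\cK_1}$, so Lemma \ref{fell} (2) gives
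\[
z\cK_2\otimes_BL^2M\preceq\cK_1\otimes_B(\overline{\cK_1}\otimes_Q\cK_2)\otimes_BL^2M\preceq\cK_1\otimes_BL^2M .
\]
Thus $\cK_1\otimes_BL^2M$ and $\cK_2\otimes_BL^2M$ are disjoint only if their left supports are orthogonal. Together with Lemma \ref{fell} (1), this gives $\cZ(\mathcal E)=\cZ(Q)$.

Hence there is a projection $f\in\mathcal E$, unique up to equivalence, with $\operatorname{Tr}(fz)=\tau(z)$ for all $z\in\cZ(Q)$. The right module $f\cY$ is isomorphic to $L^2M$, and the left action defines $\pi$. It preserves the trace because it does so on the center. Finally ${}_{\pi'}L^2M\cong f'\cY$, where $f'$ satisfies the same equations as $f$.
\end{proof}

We say that $B\subseteq M$ is of {\it finite type} if $M$ is the free product over $B$ of finitely many algebras, each of which is a finite index extension of $B$ or a crossed product $B\rtimes\mathbb Z$. Then ${}_BL^2M_B$ is discrete.

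\begin{proposition}\label{tietze}
Let $M=(M_0)_C^\sharp$ be a factor, and let $C\subseteq N$ be of finite type with $L^2N\preceq L^2M$ as $C$-bimodules. Then $(M*_CN)^\sharp_C\cong M^\sharp_C$ over $M$.
\end{proposition}
\begin{proof}
Isomorphisms over $M$ can be combined by taking free products over $M$. So, by (S1), it suffices to treat one free component $Q$ of $N$. By Lemma \ref{fell} (2), $L^2Q\otimes_CL^2M\preceq L^2M$ as $C$-$M$-bimodules.

Let $Q=C\rtimes_\alpha\mathbb Z$. Then ${}_\alpha L^2M\preceq L^2M$. By Lemma \ref{embed} with $\cK=L^2C$, a unitary of $M$ implements $\alpha$. Now $M*_CQ$ is the HNN extension of $M$ along $\alpha$, so \eqref{inner} and (S2) apply.

Let $C\subseteq Q$ have finite index. Lemma \ref{embed}, with $\cK={}_QL^2Q_C$, gives $\pi:Q\to M$. Its restriction to $C$ is unitarily conjugate to the inclusion, by the same argument as for $\alpha$. So we may assume that $\pi|_C=\mathrm{id}$. Put $\Omega=M*_CQ=(M_0*_CQ)^\sharp_C$. It is saturated, and it is a factor since its center lies in $C\cap M'$. By Lemma \ref{fell} (2), both $\pi$ and the canonical embedding of $Q$ make $L^2\Omega\sim\cK\otimes_CL^2\Omega$. Hence they are unitarily conjugate in $\Omega$. By \eqref{inner} and Lemma \ref{edges}, we have over $M$
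\[
\Omega*_Q(Q\bar\otimes L(\mathbb Z))\cong\HNN(\Omega;Q)\cong\HNN(M*_QQ;C)\cong M*_C(C\bar\otimes L(\mathbb Z)).
\]
Since the index is finite, $L^2Q\preceq L^2Q\otimes_CL^2Q$ as $Q$-bimodules, so $\cL_Q\preceq\cL_C$ in $\Omega$. Stabilize both ends and use (S2).
\end{proof}

\subsection{General Results}
Two inclusions $B\subseteq M$ and $C\subseteq N$ are called {\it Morita related} if there is a discrete $C$-$B$-bimodule $\cX$ with
\[
\overline\cX\otimes_C\cX\sim{}_BL^2M_B,\qquad\cX\otimes_B\overline\cX\sim{}_CL^2N_C .
\]
This condition involves neither multiplicities nor the multiplications of $M$ and $N$.

\begin{theorem}\label{general}
Let $B\subseteq M$ and $C\subseteq N$ be absorbing inclusions of finite type, with $M$ and $N$ factors.
\begin{itemize}
\item[(1)] If $B=C$, then $M\cong N$ over $B$ if and only if $L^2M\sim L^2N$ as $B$-bimodules.
\item[(2)] If the inclusions are Morita related, then $M\cong N$.
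\item[(3)] If $B$ and $C$ are injective and $M$ and $N$ are stably isomorphic, then the inclusions are Morita related.
\end{itemize}
\end{theorem}
\begin{proof}
(1) The condition is clearly necessary. If it holds, Proposition \ref{tietze} and (S1) identify both $M$ and $N$ with $(M*_BN)^\sharp$.

(2) Lemma \ref{embed} gives embeddings $C\subseteq M$ and $B\subseteq N$ with
\[
{}_CL^2M_M\sim\cX\otimes_BL^2M,\qquad{}_BL^2N_N\sim\overline\cX\otimes_CL^2N .
\]
By Lemma \ref{fell} (2),
\begin{equation}\label{closed}
\overline\cX\otimes_C\cX\otimes_BL^2M\sim{}_BL^2M_M .
\end{equation}
Hence $\cL_C\sim\cL_B$ in $M$, and by (S1) we may put $\widehat M=M_B^\sharp=M_C^\sharp$. Likewise put $\widehat N=N_C^\sharp=N_B^\sharp$. As $C$-bimodules,
\[
L^2N\sim\cX\otimes_B\overline\cX\preceq\cX\otimes_BL^2M\otimes_B\overline\cX\sim L^2M .
\]
So Proposition \ref{tietze} gives $\Omega:=\widehat M*_C\widehat N\cong\widehat M\cong M$. In $\Omega$, the copy of $B$ that comes from $N$ defines the $B$-$\Omega$-bimodule
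\[
L^2N\otimes_NL^2\Omega\sim\overline\cX\otimes_CL^2\Omega\sim\overline\cX\otimes_C\cX\otimes_BL^2\Omega\sim{}_BL^2\Omega ,
\]
where the last two terms refer to the copy that comes from $M$, and we used \eqref{closed}. Over the latter copy we have $\Omega=(M*_C\widehat N)_B^\sharp$. By Lemma \ref{embed} the two copies are unitarily conjugate. Therefore
\[
\HNN(\widehat M*_C\widehat N;B)\cong\Omega*_B(B\bar\otimes L(\mathbb Z))\cong\Omega\cong M .
\]
By symmetry $\HNN(\widehat M*_B\widehat N;C)\cong N$. Lemma \ref{edges} gives $M\cong N$.

(3) We use the following case of \cite[Theorem A]{Va}. Let $A=A_1*_{A_0}A_2$ be tracial and let $C\subseteq qAq$ be injective. Then either $C$ embeds into $A_0$ inside $A$ in the sense of Popa, or the algebra generated by the normalizer of $C$ embeds into some $A_i$, or that algebra is amenable relative to $A_0$.

Write $N=q\MM_k(M)q$, where $k$ is a multiple of the number of free components of $M$, and let $\cX=q(L^2M)^k$. By \eqref{diag}, $\MM_k(M)=A_1*_{A_0}A_2$, where $A_1$ and $A_2$ are injective and $A_0$ is the tensor product of $B$ with a finite dimensional algebra. The algebra generated by the normalizer of $C$ contains a unital copy of $L(\mathbb F_\infty)$, so it has no injective summand. This excludes the last two alternatives. Thus $\cX$ has a non-zero $C$-$B$-subbimodule that is finitely generated on the right.

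The closed span of all such subbimodules is invariant under $N$ and $M$, because both inclusions are of finite type. So it is all of $\cX$. By symmetry, $\cX$ is also spanned by subbimodules that are finitely generated on the left. Both properties pass to subbimodules, so every non-zero subbimodule of $\cX$ contains a non-zero finite one. Hence $\cX$ is discrete. Lemma \ref{fell} (2) now gives $\cX\otimes_BL^2M\sim\cX$. Tensoring with $\overline\cX$ over $M$, we get $\cX\otimes_B\overline\cX\sim L^2N$. The other relation follows by symmetry.
\end{proof}

\subsection{The Subfactor Case}
We consider pairs $(M,D)$ of the following two kinds, each with a rigid $C^*$-tensor category $\cC$ of finite index $D$-bimodules.
\begin{itemize}
\item[(I)] $M=M_1*_DM_2$, where $D\subsetneq M_1,M_2$ are type II$_1$ factors whose indices are finite and not both $2$. The category $\cC$ is generated by $L^2M_1$ and $L^2M_2$.
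\item[(II)] $M$ is the HNN extension of a type II$_1$ factor $N$ along $\theta:D\to N$, where $D$ and $\theta(D)$ are proper subfactors of $N$ of finite index. The category $\cC$ is generated by ${}_DL^2N_\theta$.
\end{itemize}
Categories $\cC$ of $D$-bimodules and $\cC_1$ of $D_1$-bimodules are {\it spatially Morita equivalent} if some non-zero finite index $D_1$-$D$-bimodule $\cK$ satisfies $\cK\otimes\cC\otimes\overline\cK\subseteq\cC_1$ and $\overline\cK\otimes\cC_1\otimes\cK\subseteq\cC$.

\begin{theorem}\label{main}
Let $(M,D)$ be of kind {\rm(I)} or {\rm(II)}. Then
\[
M\cong M*_D(D\bar\otimes L(\mathbb F_\infty))\ \text{over }D\quad\Longleftrightarrow\quad D'\cap M\ne\mathbf C1 .
\]
For pairs that satisfy these conditions, the following hold.
\begin{itemize}
\item[(1)] Pairs with spatially Morita equivalent categories have isomorphic factors. The fundamental group of $M$ is $\mathbf R_+^*$.
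\item[(2)] For two pairs with hyperfinite amalgams, isomorphism of the factors, stable isomorphism of the factors, and spatial Morita equivalence of the categories are equivalent.
\end{itemize}
\end{theorem}
\begin{proof}
Absorption clearly implies $D'\cap M\ne\mathbf C1$. In case (I) the converse follows from Proposition \ref{dichotomy} and Theorem \ref{absorb}, after arranging that $[M_1:D]>2$.

In case (II) we apply the same two results to the amalgamated free product \eqref{ueda}, with $B=D\oplus\theta(D)$. Here $\lambda_1=[N:D]+[N:\theta(D)]\ge4$. Thus $\MM_2(M)\cong\MM_2(M)_B^\sharp$ over $\MM_2(N)$. The stable unitary conjugates $B$ to $D\oplus D$, so $\cL_B\sim\cL_{\MM_2(D)}$. By (S1), $\MM_2(M)_B^\sharp\cong\MM_2(M_D^\sharp)$ over $\MM_2(M)$. Compression gives $M\cong M_D^\sharp$ over $N$.

Now assume absorption. The bimodule $L^2M\cong L^2M^\sharp_D$ contains all its own tensor powers. Hence its irreducible summands are exactly the irreducible objects of $\cC$. With $r=1$ in case (I) and $r=2$ in case (II), the diagonal inclusion $D^r\subseteq\MM_r(M)$ is absorbing and of finite type.

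Two such inclusions are Morita related exactly when their categories are spatially Morita equivalent. Indeed, given $\cK$, take for $\cX$ the rectangular matrices over $\cK\otimes_DL^2M$; here one uses that every $\cY\in\cC_1$ is contained in $\cK\otimes(\overline\cK\otimes\cY\otimes\cK)\otimes\overline\cK$. Conversely, given $\cX$, any irreducible subbimodule serves as $\cK$.

Every amplification $(M^t,D^t)$ is a pair of the same kind with a spatially Morita equivalent category. So Theorem \ref{general} (2) gives $\MM_r(M^t)\cong\MM_r(M)$, and the fundamental group is full. The sizes of the matrices are therefore irrelevant, and (1) and (2) follow from Theorem \ref{general}.
\end{proof}

Recall that two unitary fusion categories are Morita equivalent if one is unitarily equivalent to the category of bimodules over a connected Q-system in the other \cite{Mu}.

\begin{corollary}\label{fusion}
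Consider the pairs of kind {\rm(I)} or {\rm(II)} for which $D$ is hyperfinite and $\cC$ is a fusion category. Two of them have isomorphic factors if and only if their categories are Morita equivalent as abstract unitary fusion categories. In particular, this classifies the doubles $N*_DN$ of all finite depth hyperfinite subfactors $D\subset N$ of index greater than $2$.
\end{corollary}
\begin{proof}
In a fusion category every non-zero object has a positive tensor power that contains the unit. Apply this to $\cH_1\otimes_D\cH_2$ in case (I), and to ${}_DL^2N_\theta$ in case (II). The powers of these objects lie in $L^2M\ominus L^2D$, so $D'\cap M\ne\mathbf C1$. By Theorem \ref{main} it remains to compare the two notions of Morita equivalence.

A spatial equivalence can be implemented by an irreducible $\cK$. Then $\overline\cK\otimes\cK$ is a connected Q-system in $\cC$ whose category of bimodules is $\cC_1$. Conversely, such a Q-system is realized by a finite index extension $D\subseteq D_2$ of hyperfinite factors. This yields a category $\cC_2$ of $D_2$-bimodules that is spatially Morita equivalent to $\cC$ and unitarily equivalent to $\cC_1$. Let $\cY_i$ be the sum of the irreducible objects of $\cC_i$, for $i=1,2$. The subfactors $D_i\subseteq\End\big((\cY_i)_{D_i}\big)$ have finite depth and isomorphic standard invariants. Finite depth hyperfinite subfactors are determined by their standard invariants \cite{P94}, so these two are isomorphic. The isomorphism carries $\cY_2\otimes\overline{\cY_2}$ to $\cY_1\otimes\overline{\cY_1}$, and hence $\cC_2$ onto $\cC_1$.
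\end{proof}

\begin{remark}{\rm
Morita classes of fusion categories appeared earlier as invariants of type II$_1$ factors, through Drinfeld centers, in the work of Q.~Chen, C.~Jones and D.~Penneys \cite{CJP} on enveloping factors of subfactors. For the factors in Corollary \ref{fusion} the Morita class is a complete invariant.}
\end{remark}

\appendix

\section{Crossed Products by Free Groups}

The crossed product of the hyperfinite type II$_1$ factor by an outer action of $\mathbb F_n$ remembers $n$, by a theorem of S.~Popa and S.~Vaes \cite{PV}. One inner element changes this completely. The flexibility in the next proposition is close in spirit to the grading-preserving isomorphisms of \cite{GW}.

\begin{proposition}
Let $\mathbb F_n$ and $\mathbb F_m$, $2\le n,m<\infty$, act on a type II$_1$ factor $B$, and suppose that neither action is outer. Then $B\rtimes\mathbb F_n\cong B\rtimes\mathbb F_m$ over $B$ if and only if the two actions have the same image in $\operatorname{Out}(B)$. If $B$ is hyperfinite, the crossed products are isomorphic if and only if the bimodule categories generated by these images are spatially Morita equivalent.
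\end{proposition}
\begin{proof}
Write $\mathbb F_n=\langle a\rangle*\mathbb F_{n-1}$, and decompose $M=B\rtimes\mathbb F_n$ accordingly. Let $K\ne1$ be the kernel of $\mathbb F_n\to\operatorname{Out}(B)$. For each $k\in K$ there is a unitary $w_k\in Bu_k\cap P$.

The $L^2$-norms of the Fourier coefficients of an element of $P'\cap M$ are invariant under conjugation by $K$. Since $K$ is a non-abelian free group, every non-trivial element of $\mathbb F_n$ has infinitely many $K$-conjugates. Hence $P'\cap M=B$, and $M$ is a factor.

Being normal, $K$ contains an element $k$ whose first and last syllables lie in $\mathbb F_{n-1}$. The unitaries attached to $aka^{-1}k$ and $a^2ka^{-2}k$ are orthonormal loops of the same length. By Theorem \ref{absorb}, the finite type inclusion $B\subseteq M$ is absorbing. The irreducible summands of $L^2M$ correspond to the elements of $\mathbb F_n/K$. Both assertions now follow from Theorem \ref{general}, as in the proof of Theorem \ref{main}.
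\end{proof}

\end{document}
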